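\documentclass[11pt]{article}

\title{The Ruelle invariant and the second term in the ECH Weyl law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\op}{\operatorname}
\newcommand{\Ru}{\op{Ru}}
\newcommand{\vol}{\op{vol}}
\newcommand{\area}{\op{area}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
Hutchings conjectured that for a generic star-shaped domain in $\R^4$, the error term in the Weyl law for the ECH capacities converges to $-1/2$ times the Ruelle invariant of the boundary. He verified this for strictly convex and strictly concave toric domains. We prove the conjecture. In fact, for every smooth star-shaped domain, the error term asymptotically differs from the predicted constant by at most half the transverse area of the set of closed Reeb orbits. This bound is attained by the ball, and it is zero whenever the closed orbits have measure zero. As a corollary, the Ruelle invariant obstructs volume-filling symplectic embeddings, with no symmetry assumption.
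\end{abstract}

\section{Introduction}

\subsection{The error term in the Weyl law}

Following \cite{ruelleech}, a {\em nice star-shaped domain\/} is a compact domain $X\subset\R^4$ whose boundary $Y$ is smooth and transverse to the radial vector field. The standard Liouville form restricts to a contact form $\lambda$ on $Y$. We write $\xi$ for its kernel, $R$ for its Reeb vector field, and $\phi_t$ for the Reeb flow. The total volume of $Y$ is
\[
V=\int_Y\lambda\wedge d\lambda=2\vol(X).
\]

The ECH capacities $0=c_0(X)<c_1(X)\le\cdots$ were introduced in \cite{qech}. They are monotone under symplectic embeddings and scale like area. For a disjoint union, $c_k$ is the supremum of $\sum_ic_{k_i}$ over all decompositions $k=\sum_ik_i$. They satisfy the Weyl law $c_k(X)\sim\sqrt{2kV}$, see \cite{qech,vc}, and our subject is the {\em error term\/}
\[
e_k(X)=c_k(X)-\sqrt{2kV}.
\]
Power bounds on $e_k$ were proved by Sun \cite{sun} and by Cristofaro-Gardiner and Savale \cite{cgs}, and improved to $O(k^{1/4})$ by Hutchings \cite{ruelleech}. Edtmair \cite{edtmair} then showed that $e_k(X)=O(1)$ for every compact domain with smooth boundary.

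\subsection{The Ruelle invariant}

Trivialize $\xi$ symplectically. The linearized flow along the trajectory from $y$ to $\phi_t(y)$ is then a path in $\op{Sp}(2)$. Let $\op{rot}(y,t)$ be its rotation number, normalized so that a full turn counts as $1$. The rotation number is a quasimorphism: it is additive under concatenation up to an error of at most $1$. It also differs by at most $1$ from the number of turns made by any nonzero vector. The {\em Ruelle invariant\/} \cite{ruelle} is
\[
\Ru(X)=\lim_{t\to\infty}\frac1t\int_Y\op{rot}(y,t)\,\lambda\wedge d\lambda .
\]
It does not depend on the trivialization. The quasimorphism property makes the convergence uniform, so $\Ru$ is continuous under smooth deformations of $X$.

\begin{conjecture}[{Hutchings \cite[Conj.\ 1.5]{ruelleech}}]
\label{conj}
For a generic nice star-shaped domain, $\lim_{k\to\infty}e_k(X)=-\frac12\Ru(X)$.
\end{conjecture}

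The main theorem of \cite{ruelleech} establishes this limit for strictly convex and strictly concave toric domains. Wormleighton \cite{looijenga} extended it to convex and concave toric domains without edges of rational slope. Cristofaro-Gardiner, Magill and McDuff \cite{cmm} computed $\liminf e_k$ for general convex toric domains. There is also an analogue for link spectral invariants of autonomous Hamiltonians \cite{chmss}. In all of these cases the dynamics is integrable. See \cite{edtmair,beiner} for recent discussions of the conjecture.

\subsection{Results}

For $y\in Y$, let $T(y)$ be the minimal period of $y$, with $T(y)=\infty$ if $y$ is not periodic.

\begin{definition}
The {\em periodic area\/} of $X$ is
\[
\Pi(X)=\int_Y\frac{1}{T}\,\lambda\wedge d\lambda .
\]
\end{definition}

This is the $d\lambda$-area of a cross section meeting each closed orbit once. It is finite, and it vanishes if and only if the closed orbits have measure zero.

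\begin{theorem}
\label{thm:main}
(proved in \S\ref{sec:complete})
Every nice star-shaped domain $X\subset\R^4$ satisfies
\[
\boxed{\;\limsup_{k\to\infty}\Big|e_k(X)+\frac12\Ru(X)\Big|\le\frac12\Pi(X).\;}
\]
\end{theorem}

\begin{example}
For the ball $B(a)=\{\pi|z|^2\le a\}$ we have $\Ru=2a$ and $\Pi=a$. The lim inf and lim sup of $e_k$ are $-3a/2$ and $-a/2$, see \cite[Ex.\ 1.2]{ruelleech}. So the bound is attained on both sides.
\end{example}

A nondegenerate contact form has only countably many closed orbits, and nondegeneracy is $C^\infty$ generic. We therefore obtain:

\begin{corollary}
If the closed Reeb orbits on $\partial X$ have measure zero, then
\[
c_k(X)=2\sqrt{k\vol(X)}-\frac12\Ru(X)+o(1),
\]
and in particular $c_{k+1}(X)-c_k(X)\to0$. Thus Conjecture~\ref{conj} is true.
\end{corollary}

The hypothesis here is the same as in the two-term Weyl law of Duistermaat and Guillemin \cite{dg}. Our proof gives no rate of convergence.

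The next corollary extends \cite[Cor.\ 1.13]{ruelleech} beyond toric domains.

\begin{corollary}
Let $X$ and $X'$ be nice star-shaped domains of equal volume. If $\op{int}(X)$ symplectically embeds into $X'$, then
\[
\Ru(X)+\Pi(X)\ge\Ru(X')-\Pi(X').
\]
In particular, two domains with $\Pi=0$ and symplectomorphic interiors have the same Ruelle invariant.
\end{corollary}

\begin{proof}
A domain and its interior have the same capacities. Hence $e_k(X)\le e_k(X')$ for all $k$, and we apply Theorem~\ref{thm:main} to both domains.
\end{proof}

All of the Floer theory in the proof goes into the following statement. A {\em linking form\/} for an oriented knot $B\subset Y$ is a closed $1$-form $\mu$ on $Y\setminus B$ such that, in a tubular neighborhood with meridional angle $\vartheta\in\R/\Z$, the form $\mu-d\vartheta$ extends smoothly over $B$. Its integral over a loop is the linking number with $B$. We write $\mc A$ for symplectic action, $\op{sl}$ for self-linking number, and $c_k(\lambda)=c_k(X)$.

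\begin{theorem}
\label{thm:birkhoff}
(proved in \S\ref{sec:birkhoff})
Let $B$ be a simple Reeb orbit of $\lambda$ with $\op{sl}(B)=2g-1$. Suppose that $B$ has a linking form $\mu$ with $0<N_-\le\mu(R)\le N_+$, where $N_\pm$ are constants. Then for all integers $k\ge0$ and $n\ge g$,
\begin{align}
\label{eqn:upper}
c_k(\lambda)&\le\frac{k+g}{N_-},\\
\label{eqn:lower}
c_{k+n}(\lambda)&\ge\min\left\{c_k(\lambda)+\mc A(B),\ \frac{n+g}{N_+}\right\}.
\end{align}
\end{theorem}

The hypothesis implies that $B$ bounds a Birkhoff section of genus $g$. The conclusion can be viewed as a Riemann--Roch theorem for this surface.

\subsection{Outline of the rest of the paper}

In \S\ref{sec:birkhoff} we prove Theorem~\ref{thm:birkhoff}. We use the knot filtration on ECH introduced in \cite{calabi} and developed in \cite{nw}, and the symplectic cobordisms to torus knots of Etnyre and Golla \cite{eg}. The genus enters through the action of $H_1$ on ECH. This step was suggested by Macdonald's relations in the cohomology of symmetric products \cite{macdonald}, and by their counterpart in Seiberg--Witten theory \cite{os}.

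In \S\ref{sec:knots} we construct a long equidistributed knot to which Theorem~\ref{thm:birkhoff} applies after a small change of contact form. The Ruelle invariant appears as the second term in its self-linking number, much as in the heuristic of \cite[\S5]{ruelleech}. These knots resemble the bindings of Giroux's open books \cite{giroux}, but we need finer control in the Reeb direction and construct them combinatorially. The outcome is a version of Theorem~\ref{thm:main} with an extra error proportional to the average Lyapunov exponent.

In \S\ref{sec:twists} we remove this error by adapting the method of Bochi and Ma\~n\'e \cite{bochi}. The perturbations involved add or delete small concave toric domains, so we can bound their effect on $e_k$. Edtmair \cite{edtmair} also estimates $e_k$ by packing regions under graphs of Hamiltonians, although we do not use his results.

\section{Birkhoff sections and ECH capacities}
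\label{sec:birkhoff}

\subsection{Facts from embedded contact homology}

We use $\Z/2$ coefficients and refer to \cite{bn} for the definition of ECH. The chain complex of a disconnected contact manifold is the tensor product of those of its components. For the standard contact structure on $S^3$, the homology has a basis $\zeta_0,\zeta_1,\ldots$ with $\zeta_0=[\emptyset]$, $U\zeta_0=0$, and $U\zeta_{k+1}=\zeta_k$. If $\lambda$ is nondegenerate, then $c_k(\lambda)$ is the least $L$ such that $\zeta_k$ is represented by a cycle whose generators have action at most $L$.

We identify contact forms for $\xi$ with star-shaped hypersurfaces, and write $\lambda\le\lambda'$ if $\lambda'=f\lambda$ with $f\ge1$. The number $c_k(\lambda)$ is monotone and $C^0$ continuous in $\lambda$. A contact form can be made nondegenerate, while keeping a given Reeb orbit, by multiplying it by a function which is $C^\infty$ close to $1$ and equals $1$ to first order along that orbit.

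Let $W$ be an exact symplectic cobordism from $Y_+$ to $Y_-$, where the ends are nondegenerate and may be disconnected or empty. We need three facts.

\begin{description}
\item{(E1)} There is a map $\Phi(W):ECH(Y_+)\to ECH(Y_-)$ taking $[\emptyset]$ to $[\emptyset]$. These maps respect composition and disjoint union. If $W$ is connected, then $\Phi(W)$ intertwines the $U$ map of any component of $Y_+$ with that of any component of $Y_-$. See \cite[Thm.\ 1.9]{cc2}, the remarks following it, and \cite[Thm.\ 2.3]{qech}.
\item{(E2)} Let $J$ be a cobordism-admissible almost complex structure which is generic on the ends. Below any action level, $\Phi(W)$ is induced by a chain map $\hat\Phi$ such that $\langle\hat\Phi\alpha,\beta\rangle\ne0$ only if there is a broken $J$-holomorphic curve from $\alpha$ to $\beta$. See \cite[Thm.\ 1.9]{cc2}.
\item{(E3)} A loop $\gamma$ in a connected contact manifold acts on its ECH by the chain map $\partial_\gamma$ which counts curves of ECH index one, weighted by their intersection number with $\R\times\gamma$. If $W$ and $Y_\pm$ are connected and $H_1(W)=0$, then $\partial_\gamma\circ\Phi(W)=0$ for every loop $\gamma$ in $Y_-$. Indeed, Taubes's isomorphism with monopole Floer cohomology respects the action of $H_1$ \cite{taubes5}, and it identifies $\Phi(W)$ with the monopole cobordism map \cite[Thm.\ 1.9]{cc2}. For the latter map, acting by $\gamma$ depends only on the class of $\gamma$ in $H_1(W)$, see \cite[\S3.4]{km}.
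\end{description}

A surface in $W$ is {\em cylindrical\/} near $\partial W$ if it is tangent there to the Liouville vector field. Let $\Sigma\subset W$ be a connected embedded symplectic surface which is cylindrical near $\partial W$ and meets each boundary component in at most one circle, a simple Reeb orbit. Let $\mu\in H^1(W\setminus\Sigma;\Z)$ take the value $1$ on a meridian.

We define a function $\mc F$ on the simple Reeb orbits in $\partial W$, and extend it additively to orbit sets. If $\gamma$ is not part of $\partial\Sigma$, then $\mc F(\gamma)=\mu(\gamma)$. If $\gamma\subset\partial\Sigma$, then $\mc F(\gamma)$ is the rotation number of $\gamma$ in the framing whose pushoff is annihilated by $\mu$. The next lemma is the argument of \cite[\S5]{calabi}.

\begin{lemma}
\label{lem:filtration}
The ECH differentials of $Y_\pm$ do not increase $\mc F$. Suppose that the completion of $\Sigma$ is $J$-holomorphic, and that there is a broken $J$-holomorphic curve from $\alpha$ to $\beta$ with no component covering $\Sigma$. Then $\mc F(\alpha)\ge\mc F(\beta)$.
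\end{lemma}

\begin{proof}
Truncate the cobordism level far out on its ends. The value of $\mu$ on its positive boundary, minus the value on its negative boundary, is its intersection number with $\Sigma$. This is nonnegative. By the winding bounds of \cite{hwz}, a positive end at the $m$-fold cover of $\gamma\subset\partial\Sigma$ has $\mu\le m\mc F(\gamma)$, and a negative end has $\mu\ge m\mc F(\gamma)$. So $\mc F$ does not increase across this level. The same argument applies to curves in the symplectizations, with $\R\times\gamma$ in place of $\Sigma$. Covers of $\R\times\gamma$ itself do not change $\mc F$.
\end{proof}

\subsection{A neighborhood of a punctured torus}
\label{sec:model}

Let $\Sigma_0$ be a compact symplectic surface of genus $g_0\in\{0,1\}$ with connected boundary. Let $\beta$ be a primitive of its area form whose Liouville vector field $\mc Y$ points outward. Choose a Morse function $f:\Sigma_0\to[0,1]$ with $f^{-1}(1)=\partial\Sigma_0$. We require its critical points to be one interior minimum $e$ and, if $g_0=1$, two saddles $h_1,h_2$ with $f(h_1)=f(h_2)<1/2$. By taking $f$ to be $C^1$ small outside a collar and increasing along $\mc Y$ in the collar, we arrange that $1-f+df(\mc Y)>0$. For small $w>0$, let
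\[
P=\{(x,z)\in\Sigma_0\times\C\mid\pi|z|^2\le w(1-f(x))\},\qquad Z=\partial P.
\]
The sum of $\beta$ and the standard Liouville form on $\C$ makes $P$ a Liouville domain. In particular $[\emptyset]\ne0$ in $ECH(Z)$, by (E1).

The circle $B_0=\partial\Sigma_0\times\{0\}$ is a Reeb orbit. On its complement, with $t=\arg(z)/2\pi$, the contact form is $\beta+w(1-f)dt$. The Reeb vector field is a positive multiple of $\partial_t+wX_f$, where $X_f$ is the Hamiltonian vector field of $f$. Define $\mc F$ using the class $[dt]$. The critical points of $f$ give Reeb orbits, also denoted $e$ and $h_i$, with $\mc F=1$ and action $w(1-f)$. Every other simple orbit, including $B_0$, has $\mc F\ge c/w$ and action at least $c$, for some $c>0$ independent of $w$.

Fix a small $w$, and perturb $Z$ slightly to make it nondegenerate while keeping $B_0$. The generators with $\mc F<2$ are still just $\emptyset$, $e$ and the $h_i$. Let $G\subset ECH(Z)$ be the image of the homology of the subcomplex $\{\mc F<1+g_0\}$.

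\begin{lemma}
\label{lem:model}
If the perturbation is small enough, then every class in $G$ which is annihilated by $H_1(Z)$ is a multiple of $[\emptyset]$.
\end{lemma}

\begin{proof}
For $g_0=0$ the subcomplex is spanned by $\emptyset$, so assume that $g_0=1$. We have $c_1(\xi)=0$. Computing with the disks $\{x\}\times\C\cap P$, the generators $\emptyset,h_i,e$ have gradings $0,1,2$. A connected curve between two of these generators has Fredholm index equal to the grading difference plus twice its genus. So the relevant curves of index one are cylinders from $e$ to $h_i$ and planes bounded by $h_i$.

We first count these curves for the unperturbed form, with $J$ invariant under the circle action generated by $K=\partial_t$. Their moduli spaces modulo $\R$ are compact, since the actions leave no room for breaking. Each curve has genus zero, index one, and one even puncture, so its normal Chern number is zero. It is therefore immersed \cite{hwz} and automatically regular \cite[Thm.\ 1]{wendl}. Hence there are finitely many curves, and the count is unchanged by a small perturbation of the contact form and $J$.

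Being isolated, each curve is invariant under the circle action, and so is tangent to $K$ and $JK$. We have $JK=-\lambda(K)\partial_s+JK_\xi$, where $K_\xi$ is the component of $K$ in $\xi$. Since $\iota_Kd\lambda=w\,df$, the projection of $JK$ to $\op{int}(\Sigma_0)$ is the gradient of $f$ for some metric. Thus the cylinders correspond to gradient trajectories from $e$ to $h_i$, and the planes to trajectories from $h_i$ to $\partial\Sigma_0$. Conversely, each such trajectory sweeps out a holomorphic cylinder. In the second case this cylinder closes up to a plane at a point of $\R\times B_0$, where $JK$ vanishes and is normally attracting.

The two trajectories from $e$ to $h_i$ form a loop $a_i$, and the two from $h_i$ to the boundary form an arc $b_i$. Modulo $2$ we have $a_1\cdot a_2=1$ and $a_i\cdot b_j=\delta_{ij}$. For a loop $\gamma$ in $\op{int}(\Sigma_0)\times\{t=0\}$ it follows that
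\[
\partial_\gamma e=(\gamma\cdot a_1)h_1+(\gamma\cdot a_2)h_2,\qquad\partial_\gamma h_i=(\gamma\cdot b_i)\emptyset .
\]
Now suppose that the class of a cycle $xe+y_1h_1+y_2h_2+z\emptyset$ is annihilated by $H_1(Z)$. Applying $\partial_{a_2}\partial_{a_1}$ gives $x[\emptyset]=0$, so $x=0$. Applying $\partial_{a_i}$ then gives $y_i=0$.
\end{proof}

\subsection{An estimate from a symplectic surface}

Let $\lambda_+=\lambda^0>\lambda^1>\cdots>\lambda^n=\lambda_-$ be contact forms for $\xi$, with $n\ge1$ and $\lambda_\pm$ nondegenerate. Let $W\subset\R^4$ be the region between $\lambda_+$ and $\lambda_-$, and let $W_i$ be the region between $\lambda^{i-1}$ and $\lambda^i$. Let $\Sigma\subset W$ be a connected embedded symplectic surface, cylindrical near $\partial W$. Assume that its boundary consists of a simple orbit $B_+$ of $\lambda_+$ and possibly a simple orbit $B_-$ of $\lambda_-$.

Since $H^2(W)=0$, there is a class $\mu$ as in Lemma~\ref{lem:filtration}. On the two ends it is the linking number with $B_\pm$. Write $\mc F_\pm$ for the resulting filtrations, so that $\mc F_-=0$ if there is no $B_-$.

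\begin{proposition}
\label{prop:surface}
Suppose that each $\op{int}(W_i)$ contains a compact subsurface $\Sigma_i\subset\Sigma$ with connected boundary and genus $g_i\in\{0,1\}$. Let $x$ be a cycle for $\lambda_+$ representing $\zeta_{k+n}$. Then $\zeta_k$ is represented by a cycle $x'$ for $\lambda_-$ with the following property. For each generator $\alpha'$ in $x'$ there is a generator $\alpha$ in $x$ satisfying at least one of:
\begin{description}
\item{(i)} $\mc F_+(\alpha)\ge\mc F_-(\alpha')+n+\sum_ig_i$.
\item{(ii)} $\mc A(\alpha)\ge\mc A(B_+)$, and if there is no $B_-$ then $\mc A(\alpha)\ge\mc A(B_+)+\mc A(\alpha')$.
\end{description}
\end{proposition}

\begin{proof}
We may assume that every $\lambda^i$ is nondegenerate. By the symplectic neighborhood theorem, $\op{int}(W_i)$ contains a copy $P_i$ of the model from \S\ref{sec:model}, with $\Sigma\cap P_i=\Sigma_i\times\{0\}$. We choose the normal framing so that $\mu=[dt]$. Because $\partial\Sigma_i$ is connected, we can take $\beta$ to differ from the restriction of the Liouville form by an exact form. After adding an exact form supported near $P_i$, the Liouville form on $W$ agrees near $P_i$ with that of the model. Write $Z_i=\partial P_i$, and let $G_i\subset ECH(Z_i)$ be the subspace in Lemma~\ref{lem:model}.

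Consider the cobordism $W_i\setminus\op{int}(P_i)$ from $S^3$ to $S^3\sqcup Z_i$. Its map intertwines $U$ with both $U\otimes1$ and $1\otimes U$. So it has the form
\begin{equation}
\label{eqn:coproduct}
\zeta_K\longmapsto\sum_{j=0}^K\zeta_{K-j}\otimes\eta_j,\qquad\eta_0=[\emptyset],\quad U\eta_{j+1}=\eta_j .
\end{equation}
The classes $\eta_j$ are linearly independent, since $\eta_0\ne0$ and $U\eta_0=0$.

Fill in the negative $S^3$ with the star-shaped domain that it bounds. This domain induces a functional $\epsilon$ with $\epsilon(\zeta_0)=1$. The filled cobordism is a ball minus a neighborhood of a graph, so it has $H_1=0$. By (E3), the class $\sum_j\epsilon(\zeta_{K-j})\eta_j$ is annihilated by $H_1(Z_i)$ for every $K$. By induction, so is every $\eta_j$. Lemma~\ref{lem:model} now shows that
\[
\eta_1\notin G_i+\op{span}\{\eta_j\mid j\ne1\}.
\]
Hence there is a functional on $ECH(Z_i)$ which is $1$ on $\eta_1$ and zero on $G_i$ and on the other $\eta_j$. As it vanishes on $G_i$, it is represented by a cocycle $\ell_i$ which vanishes on all generators with $\mc F<1+g_i$.

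Let $W^\circ=W\setminus\bigcup_i\op{int}(P_i)$. The surface $\Sigma^\circ=\Sigma\cap W^\circ$ is connected and cylindrical near $\partial W^\circ$. Choose $J$ making its completion holomorphic, let $\hat\Phi$ be a chain map for $W^\circ$ as in (E2), and put
\[
x'=(1\otimes\ell_1\otimes\cdots\otimes\ell_n)\hat\Phi x .
\]
By \eqref{eqn:coproduct} and the composition property, $x'$ represents $\zeta_k$.

For each $\alpha'$ in $x'$, there is a broken curve from some $\alpha$ in $x$ to $\alpha'\sqcup\beta_1\sqcup\cdots\sqcup\beta_n$, where $\mc F(\beta_i)\ge1+g_i$. If no component covers $\Sigma^\circ$, then Lemma~\ref{lem:filtration} gives (i). Otherwise, remove one copy of $\Sigma^\circ$ from the cobordism level. What remains is a holomorphic current, and if there is no $B_-$ it retains all of the negative ends in $S^3$. Since holomorphic currents do not increase action, we obtain (ii).
\end{proof}

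\subsection{Proof of Theorem~\ref{thm:birkhoff}}

We may assume that $\lambda$ is nondegenerate. Indeed, a small perturbation as above changes $R$ by a $C^1$ small vector field vanishing on $B$, and so changes $\mu(R)$ uniformly little. For the filtration defined by $B$, every orbit set satisfies
\begin{equation}
\label{eqn:compare}
N_-\mc A(\alpha)\le\mc F(\alpha)\le N_+\mc A(\alpha).
\end{equation}
For orbits other than $B$ this follows by integrating $\mu(R)$. For $B$ itself, integrate along trajectories which follow $B$ closely for many periods.

\begin{proof}[Proof of \eqref{eqn:lower}]
Write $\mu=du$ with $u:Y\setminus B\to\R/\Z$. The closure of a fiber of $u$ is an embedded surface $S$ with boundary $B$, whose interior is transverse to $R$. Thus $d\lambda>0$ on the interior, so $S$ has no closed components and is connected. Projecting $\xi$ to $TS$ along $R$ gives the usual formula $\op{sl}(B)=-\chi(S)$, so $S$ has genus $g$.

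The case $n=0$ is trivial. Otherwise choose $n$ disjoint subsurfaces of $\op{int}(S)$ with connected boundary, of which $g$ have genus one and the rest are disks. We work in $[-\epsilon,0]\times Y$ with the Liouville form $e^s\lambda$. Take the graph over $S$ of a function which is $C^1$ close to $-\epsilon/2$, equals $-\epsilon/2$ near $B$, and takes distinct constant values on the subsurfaces. Attach the cylinder $[-\epsilon/2,0]\times B$ and round the corner. The resulting surface is symplectic, because near the corner $ds\wedge\lambda$ and $d\lambda$ are nonnegative on it and do not both vanish.

Apply Proposition~\ref{prop:surface} with $\lambda_+=\lambda$ and $\lambda_-=e^{-\epsilon}\lambda$, to a cycle $x$ of action at most $c_{k+n}(\lambda)$. Some generator $\alpha'$ of $x'$ has action at least $e^{-\epsilon}c_k(\lambda)$. In case (i), \eqref{eqn:compare} gives $N_+c_{k+n}(\lambda)\ge n+g$. In case (ii) we get $c_{k+n}(\lambda)\ge\mc A(B)+e^{-\epsilon}c_k(\lambda)$. Now let $\epsilon\to0$.
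\end{proof}

\begin{proof}[Proof of \eqref{eqn:upper}]
By Bennequin's theorem \cite{bennequin}, $B$ is transversely isotopic to the closure of a braid $b$ on $p\ge2$ strands. After conjugation, $b$ induces the same permutation as $b_0=\sigma_1\cdots\sigma_{p-1}$. The full twist $b_0^p$ is central, and is the product of the standard generators of the pure braid group, each of which is conjugate to $\sigma_1^2$. So if $q\equiv1\pmod p$ is large, then $b^{-1}b_0^q$ is a product of $n\ge1$ conjugates of $\sigma_1^2$. That is, $n$ positive crossing changes turn $B$ into the $(p,q)$ torus knot. Comparing self-linking numbers gives
\[
n=g'-g,\qquad g'=\tfrac12(p-1)(q-1).
\]

By \cite[Lem.\ 2.4]{eg}, the trace of this homotopy in a long enough piece of the symplectization is an immersed symplectic annulus. It has $n$ positive double points at distinct heights, and we can take it to be cylindrical near its ends. By \cite[Lem.\ 2.6]{eg}, the double points can be resolved symplectically. This gives a surface as in Proposition~\ref{prop:surface}, with $B_-=B$ and all $g_i=1$.

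On the boundary of the ellipsoid $E(q,p)$, the torus knot is realized by a Reeb orbit $B_+$ of action $pq$. The only shorter simple orbits are the two axes. Their actions $p$ and $q$ equal their linking numbers with $B_+$. The capacities of the ellipsoid are the numbers $ip+jq$ with $i,j\ge0$, listed in order with repetitions \cite{qech}. These omit exactly $g'$ nonnegative integers, so
\[
c_{k+n}(E(q,p))\le k+n+g'=k-g+(p-1)(q-1).
\]
We take $q$ so large that this is at most $pq-1$. After a small nondegenerate perturbation keeping $B_+$, the class $\zeta_{k+n}$ is then represented by a cycle $x$ whose generators involve only the axes. They satisfy $\mc F_+\le k+n+g'$ and $\mc A<\mc A(B_+)$.

Let $\lambda_+$ be a large multiple of the perturbed form, and apply Proposition~\ref{prop:surface} with $\lambda_-=\lambda$. Case (ii) cannot occur. So every generator of $x'$ has $\mc F_-\le k+n+g'-2n=k+g$, and \eqref{eqn:compare} completes the proof.
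\end{proof}

\section{Approximating the contact volume by a knot}
\label{sec:knots}

Define the {\em deviation\/} and the {\em average Lyapunov exponent\/} of $X$ by
\[
\delta(X)=\limsup_{k\to\infty}\Big|e_k(X)+\frac12\Ru(X)\Big|,\qquad
\Lambda(X)=\lim_{t\to\infty}\frac1t\int_Y\log\|d\phi_t|_\xi\|\,\lambda\wedge d\lambda .
\]
The goal of this section is:

\begin{proposition}
\label{prop:lyapunov}
There is an absolute constant $C$ such that $\delta(X)\le C(\Lambda(X)+\Pi(X))$ for every nice star-shaped domain $X$.
\end{proposition}

\subsection{Choosing a time scale}

\begin{definition}
Let $J$ be a $d\lambda$-compatible complex structure on $\xi$, and let $F$ be a positive smooth function on $Y$. The pair $(J,F)$ is {\em admissible\/} if:
\begin{description}
\item{(i)} The linearized flow of $R/F$ on $TY/\R R\simeq\xi$ changes the logarithm of the length of any vector at a rate of at most $10^{-5}$. Here lengths are measured by $d\lambda(\cdot,J\cdot)$.
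\item{(ii)} The vector field $R/F$ has no closed orbit of period at most $10^3$.
\end{description}
We write $\kappa=\int_YF\,\lambda\wedge d\lambda$.
\end{definition}

\begin{lemma}
\label{lem:admissible}
For each $\epsilon>0$ there is an admissible pair with $\kappa\le10^5(\Lambda(X)+\Pi(X))+\epsilon$.
\end{lemma}

\begin{proof}
We average as in \cite{bochinavas}. The compatible complex structures on $\xi_y$ form a hyperbolic plane, in which we take the distance to be the logarithm of the maximal ratio of lengths. Fix $J_0$, and let $J_t(y)$ be the pullback of $J_0(\phi_t(y))$ by $d\phi_t$. For large $t_0$, let $J(y)$ be the barycenter of the path $\{J_t(y)\}_{t\in[0,t_0]}$. This depends smoothly on $y$.

The pullback of $J(\phi_s(y))$ is the barycenter of the path over $[s,s+t_0]$. The barycenter is $1$-Lipschitz for the $L^1$ Wasserstein distance \cite[Thm.\ 6.3]{sturm}. Hence the Reeb flow changes logarithms of $J$-lengths at $y$ at a rate of at most $r(y)=t_0^{-1}\log\|d\phi_{t_0}|_{\xi_y}\|$, where the norm is defined by $J_0$. Any smooth $F>10^5r+10^3/T$ now gives an admissible pair. The right side is bounded and upper semicontinuous, so its integral is approximated by the integrals of such functions $F$.
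\end{proof}

\subsection{Construction of the knot}

\begin{proposition}
\label{prop:knot}
There is an absolute constant $C_0$ with the following property. Let $(J,F)$ be admissible and let $c\in\R$. For all sufficiently large real $N$, there are a contact form $\lambda'=(1+F'/N)\lambda$ with Reeb vector field $R'$, a simple orbit $B$ of $R'$, and a linking form $\mu$ for $B$, such that:
\begin{description}
\item{(a)} $|F'-cF|\le C_0F$.
\item{(b)} $N\le\mu(R')\le2N$ everywhere, or $N/2\le\mu(R')\le N$ everywhere, whichever we prescribe.
\item{(c)} $|\mc A(B)-NV|\le C_0(1+|c|)\kappa$, where the action is taken with respect to $\lambda'$.
\item{(d)} $|\op{sl}(B)-N^2V+N\Ru(X)|\le C_0(1+|c|)\kappa N$.
\end{description}
\end{proposition}

\begin{proof}
{\em Step 1. Rescaling.\/}
Let
\[
\lambda_N=(1+cF/N)\lambda,\qquad\Theta=N\lambda_N,\qquad\nu=F\lambda_N,
\]
and let $v$ span the kernel of $d\Theta$, with $\nu(v)=1$. Let $M$ be a large absolute constant, to be fixed in Step 3. Give $TY=\R v\oplus\xi$ the metric $\nu^2+M^{-2}d\Theta(\cdot,J\cdot)$, and let $d\vol$ be its volume form. Then $d\Theta=M^2\iota_vd\vol$, so $v$ preserves $d\vol$. The total volume is $M^{-2}\kappa N(1+o(1))$.

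At each $y\in Y$, take a transverse disk with Darboux coordinates $z$ for $M^{-2}d\Theta$ which are unitary at $y$. We obtain these by rescaling a family of charts which is bounded in $C^\infty$. Flowing by $v$ gives coordinates $(\tau,z)$ with $|\tau|,|z|\le200$. The disk shrinks to $y$ as $N\to\infty$, so by (ii) this chart is embedded for large $N$. In these charts, uniformly as $N\to\infty$:
\begin{itemize}
\item $v=\partial_\tau$, and $d\Theta$ is $M^2$ times the area form in $z$.
\item $\nu\to d\tau$ in $C^\infty$, and by (i) the metric is within one percent of the Euclidean one.
\item The transition maps approach, in $C^\infty$, affine maps $(\tau,z)\mapsto(\tau+\tau_0,Az+z_0)$ with $A$ close to a rotation.
\end{itemize}
In this proof, {\em bounded\/} means bounded in these charts, together with any fixed number of derivatives, by an absolute constant once $N$ is large. How large $N$ must be may depend on $\lambda,J,F,c$. We identify $1$-currents with distributional $2$-forms. Two $1$-cycles are {\em equivalent\/} if their difference bounds a $2$-current with bounded mass in each unit ball. We will find a knot, equivalent to $d\Theta$, along which $\nu$ is uniformly positive.

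\medskip
{\em Step 2. A positive real cycle.\/}
Let $\{x_i\}$ be a maximal $1$-separated subset of $Y$. Let $\chi_i$ be the indicator function of the ball of radius $3$ about $x_i$, divided by the sum of all these indicator functions. Join each pair of points $x_i,x_j$ at distance at most $20$ by an edge $[i,j]=-[j,i]$ which is straight in the chart at one of its endpoints. With $\psi$ the time $10$ flow of $v$, put
\[
m_{ij}=\frac{M^2}{10}\int_Y\chi_i\cdot(\chi_j\circ\psi)\,d\vol,\qquad m=\sum_{i,j}m_{ij}[i,j].
\]
Since $\psi$ preserves volume, $m$ is a cycle. If $m_{ij}\ne0$, then $x_j$ is within $6.1$ of $\psi(x_i)$. So $[i,j]$ has length at most $17$, and $\nu\ge1/5$ on its unit tangent vector.

The cycle $m$ is equivalent to $d\Theta$. To see this, note that $d\Theta=\frac{M^2}{10}\int\gamma_y\,d\vol(y)$, where $\gamma_y$ is the trajectory from $y$ to $\psi(y)$. Span a quadrilateral on $\gamma_y$, the edge $[i,j]$, and the segments from $y$ to $x_i$ and from $\psi(y)$ to $x_j$. Integrate these quadrilaterals with weight $\frac{M^2}{10}\chi_i(y)\chi_j(\psi(y))$ and sum over $i,j$. The two families of segments cancel, again because $\psi$ preserves volume.

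Call $[i,j]$ {\em heavy\/} if $x_j$ is within $5$ of $\psi(x_i)$. Then $m_{ij}\ge c_1M^2$, with $c_1>0$ independent of $M$. If $x_i$ and $x_{i'}$ are within $3$ of each other and $x_j$ is within $1$ of $\psi(x_i)$, then $[i,j]$ and $[i',j]$ are both heavy. Hence the endpoints of any edge are joined by a path of at most $50$ heavy edges, traversed in either direction and contained in one chart. In particular the heavy edges form a connected graph on all the vertices.

\medskip
{\em Step 3. Rounding.\/}
Attach a triangle to each triple of points $x_i$ with pairwise distances at most $20$. Any loop of edges of length at most $17$ bounds in this $2$-complex. Indeed, take a null-homotopy of the corresponding geodesic polygon in $Y$, triangulate it finely, and move each vertex to a nearest $x_i$. So $m=\partial\Xi$ for a real $2$-chain $\Xi$.

Round the coefficients of $\Xi$ down to integers and take the boundary. This gives an integer cycle equivalent to $m$, of the form
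\[
\sum_{i,j}\lfloor m_{ij}\rfloor[i,j]+r,
\]
where the coefficients of $r$ are bounded independently of $M$. Replace each edge in $r$ by a path of heavy edges as above. The result is an equivalent integer cycle. Its coefficient is at least $c_1M^2-c_2$ on heavy edges, with $c_2$ independent of $M$, and is $\lfloor m_{ij}\rfloor\ge0$ on the other edges $[i,j]$ of $m$. No further edges occur. Now fix $M$ with $c_1M^2>c_2$.

We have obtained a connected directed multigraph in which each vertex has equal in-degree and out-degree. An Euler circuit is a single closed polygon, equivalent to $d\Theta$, with bounded length in each unit ball. After rounding its corners, it becomes an immersed curve with bounded derivatives and with $\nu\ge1/6$ on its unit tangent vector.

We make this curve uniformly embedded by general position. Points at small parameter distance are already separated, since $\tau$ increases along the curve. Cover the parameter circle by unit arcs, and color them with a bounded number of colors so that arcs of the same color have images far apart. Treat the colors in turn, translating each arc by a small vector in a chart and cutting off the translation on the adjacent arcs. The vectors which bring an arc within $\epsilon$ of a nonadjacent part of the curve form a set of volume $O(\epsilon)$. So each color achieves a definite separation, and this survives if the translations for later colors are much smaller. The result is a knot $B$, equivalent to $d\Theta$, with $\nu(\dot B)\ge1/7$ at unit speed. It has a tubular neighborhood of definite radius with bounded coordinates.

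\medskip
{\em Step 4. The linking form.\/}
Let $b$ be the form $d\vartheta$ in these coordinates, multiplied by a radial cutoff function. As currents, $db=[B]-\omega_B$, where $\omega_B$ is a bounded smooth $2$-form. Then $\omega_B-d\Theta=d\Xi'$, where $\Xi'$ has bounded mass in unit balls.

We apply de Rham's regularization \cite[\S15]{derham}, using a cover by charts with a bounded number of colors. It provides operators with $1-\mc R=d\mc H+\mc Hd$ and $d\mc R=\mc Rd$. Here $\mc R$ takes currents with bounded mass in unit balls to bounded smooth forms, and $\mc H$ takes bounded smooth forms to bounded smooth forms. So
\[
a_0=\mc R\Xi'+\mc H(\omega_B-d\Theta)
\]
is a bounded smooth primitive of $\omega_B-d\Theta$. Put
\[
a=a_0+b,\qquad\mu=\Theta+a .
\]
Then $d\mu=[B]$, so $\mu$ is a linking form. Every smooth $1$-form $\alpha$ satisfies
\begin{equation}
\label{eqn:stokes}
\int_B\alpha=\int_Y\mu\wedge d\alpha .
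\end{equation}
The length of $B$ and the $L^1$ norm of $a$ are bounded by a constant times the volume, so both are $O(\kappa N)$.

\medskip
{\em Step 5. The contact form.\/}
Let $c'$ be a constant. Choose a function $H_0$, supported in the tubular neighborhood and vanishing on $B$, such that along $B$ we have
\[
dH_0=\frac{\iota_{\dot B}(d\Theta+c'd\nu)}{\nu(\dot B)} .
\]
This is possible because the right side annihilates $\dot B$. Since $d\nu\to0$, we can take $H_0$ to be bounded independently of $c'$. Put $H=c'+H_0$ and
\[
\Theta'=\Theta+H\nu,\qquad\lambda'=\Theta'/N=(1+HF/N)\lambda_N .
\]
Then $\iota_{\dot B}d\Theta'=0$, so $B$ is a Reeb orbit of $\lambda'$.

Let $v'$ span the kernel of $d\Theta'$, with $\nu(v')=1$. In the charts, $d\Theta'=d\Theta+dH_0\wedge d\tau+o(1)$, so $v'$ is bounded. As $v'$ is also tangent to $B$, the function $d\vartheta(v')$ has bounded absolute value. So $|a(v')-H_0|\le C_1$ for an absolute constant $C_1$ which does not depend on $c'$. Now
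\[
\frac{\mu(R')}{N}=\frac{\mu(v')}{\Theta'(v')}=1+\frac{a(v')-H_0-c'}{N/F+H}.
\]
Taking $c'=-C_1$ or $c'=C_1$ gives the two alternatives in (b). In both cases (a) holds.

\medskip
{\em Step 6. Action and self-linking number.\/}
By \eqref{eqn:stokes},
\begin{equation}
\label{eqn:inttheta}
\int_B\Theta=N^2\int_Y\lambda_N\wedge d\lambda_N+\int_Ya\wedge d\Theta=N^2V+O((1+|c|)\kappa N).
\end{equation}
Since $N\mc A(B)=\int_B\Theta+\int_BH\nu$, this proves (c).

Let $E$ be a section of $\xi$ of unit $J$-length. Let $2\pi\rho(y)$ be the angular velocity, relative to the frame $(E,JE)$, of the vector $E(y)$ under the linearized flow of $R$. By (i), the angular velocity of any other vector differs from this by $O(F)$. Therefore
\begin{equation}
\label{eqn:rho}
\Ru(X)=\int_Y\rho\,\lambda\wedge d\lambda+O(\kappa).
\end{equation}
The self-linking number is the integral of $\mu$ over a small pushoff of $B$ along $E$. So it equals $\int_B(\Theta+a_0)$ plus the winding number of $E$ in the tubular coordinates.

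In a chart, the coordinate vectors in the $z$ directions are invariant under the flow of $v$. The angle from one of them to $E$, counted in turns, has $\tau$-derivative $-\rho/F+O(1)$ and $z$-derivatives $o(1)$. Changing from this frame to the tubular coordinates changes the winding along a unit arc of $B$ by $O(1)$. Summing over such arcs gives
\begin{equation}
\label{eqn:sl}
\op{sl}(B)=\int_B\Theta-\int_B\rho\lambda+O(\kappa N).
\end{equation}
Finally, the fixed $2$-form $d(\rho\lambda)$ tends to zero in the charts. So \eqref{eqn:stokes} gives
\[
\int_B\rho\lambda=N\int_Y\rho\,\lambda\wedge d\lambda+o(N).
\]
Together with \eqref{eqn:inttheta}, \eqref{eqn:rho} and \eqref{eqn:sl}, this proves (d).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lyapunov}}

By Lemma~\ref{lem:admissible}, it suffices to show that $\delta(X)\le C\kappa$ for every admissible pair. We abbreviate $\Ru=\Ru(X)$. When $c$ is an absolute constant, the knot in Proposition~\ref{prop:knot} has $\op{sl}(B)=2g-1$ with
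\begin{equation}
\label{eqn:genus}
g=\tfrac12N^2V-\tfrac12N\Ru+O(\kappa N),\qquad\mc A(B)=NV+O(\kappa).
\end{equation}
Here and below the implied constants are absolute, provided that $N$ is large.

\medskip
{\em The upper bound.\/}
Take $N=\sqrt{2k/V}$ and $c=C_0$, so that $\lambda'\ge\lambda$. Prescribe $\mu(R')\ge N$. Then \eqref{eqn:upper} and \eqref{eqn:genus} give
\[
c_k(\lambda)\le c_k(\lambda')\le\frac{k+g}{N}=\sqrt{2kV}-\frac12\Ru+O(\kappa).
\]

{\em The lower bound.\/}
Let $\mc N(L,\lambda)$ be the least $k$ such that $c_k(\lambda)\ge L$. This is nonincreasing in $\lambda$. For large $L$, define
\[
\lambda^{(L)}=\Big(1-\frac{16C_0VF}{L}\Big)\lambda,\qquad Q(L)=\frac{L^2+L\Ru}{2V},\qquad D(L)=\mc N(L,\lambda^{(L)})-Q(L).
\]
Apply Proposition~\ref{prop:knot} with $N=L/(2V)$ and $c=-9C_0$, prescribing $\mu(R')\le N$. Let $L'=L-\mc A(B)$. By \eqref{eqn:genus}, we have $L/3\le L'\le4L/5$. Since $-10C_0F\le F'\le-8C_0F$, it follows that
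\[
\lambda^{(L')}\le\lambda'\le\lambda^{(L)} .
\]
Let $n=\lceil NL\rceil-g$. By \eqref{eqn:genus},
\[
n=\tfrac32N^2V+\tfrac12N\Ru+O(\kappa N)=Q(L)-Q(L')+O(\kappa N).
\]
In particular $n\ge g$. Inequality \eqref{eqn:lower} with $k=\mc N(L',\lambda')$ gives $c_{k+n}(\lambda')\ge L$. Therefore
\[
\mc N(L,\lambda^{(L)})\le\mc N(L,\lambda')\le\mc N(L',\lambda')+n\le\mc N(L',\lambda^{(L')})+n .
\]
Thus $D(L)\le D(L')+C\kappa L/V$ for all $L$ beyond some $L_0$, with $C$ absolute.

We may assume that $\lambda^{(L)}\ge\lambda/2$ for $L\ge L_0/3$, so that $D$ is bounded above on $[L_0/3,L_0]$. Iterating and summing a geometric series gives $D(L)\le5C\kappa L/V+C_2$, with $C_2$ independent of $L$. Since $\lambda\ge\lambda^{(L)}$, we conclude that
\[
\mc N(L,\lambda)\le Q(L)+5C\kappa L/V+C_2 .
\]
For $L=\sqrt{2kV}-\frac12\Ru-6C\kappa$ and $k$ large, the right side is at most $k$. Hence $c_k(\lambda)\ge L$, as required. \qed

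\section{Removing the Lyapunov exponent}
\label{sec:twists}

\subsection{Twists}

A {\em transversal\/} is a finite disjoint union $S\subset Y$ of closed disks transverse to $R$, each with Darboux coordinates $z$. For small $t_0$, the flow box $[0,t_0]\times S$ is embedded. It has a neighborhood in $\R^4$ with coordinates $(s,t,z)$ in which the symplectic form is $ds\wedge dt+d\lambda|_S$ and $X=\{s\le0\}$. Fix a function $\chi(t)\ge0$ with integral $1$, positive on an open interval whose closure lies in $(0,t_0)$ and zero elsewhere.

Let $D_i\subset\op{int}(S)$ be finitely many disjoint ellipses, of areas $a_i$. Choose affine symplectic coordinates identifying $D_i$ with $\{\pi|z|^2\le a_i\}$. Let $f_i:[0,a_i]\to\R$ be smooth and convex, positive on $[0,a_i)$, and zero to infinite order at $a_i$. Let $H$ equal $f_i(\pi|z|^2)$ on $D_i$ and zero elsewhere. Its time one flow $\varphi$ rotates each circle in $D_i$ by $|f_i'|$ turns.

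Define $X^\pm$ by replacing $\{s\le0\}$ with $\{s\le\pm\chi(t)H(z)\}$. If $H$ is $C^1$ small, then these are nice star-shaped domains with $X^-\subset X\subset X^+$. We call them {\em twists\/} of $X$.

\begin{lemma}
\label{lem:twist}
If $|f_i'|\le\sigma$ for all $i$, then
\begin{align*}
\liminf_{k\to\infty}e_k(X)&\ge\liminf_{k\to\infty}e_k(X^-)-\frac{1+\sigma}{2}\sum_ia_i,\\
\limsup_{k\to\infty}e_k(X)&\le\limsup_{k\to\infty}e_k(X^+)+\frac{1+\sigma}{2}\sum_ia_i .
\end{align*}
\end{lemma}

\begin{proof}
Let $(X_1,X_2)$ be $(X^-,X)$ or $(X,X^+)$, and write $V_j=2\vol(X_j)$. The part of $\op{int}(X_2)\setminus X_1$ over $D_i$ is symplectomorphic to $\{0<t<1,\ 0<s<H(z)\}$. This has the same volume as the concave toric domain
\[
\Omega_i=\{(z,u)\in D_i\times\C\mid\pi|u|^2\le H(z)\}.
\]
Moreover it admits a symplectic embedding of $(1-\epsilon)\Omega_i$ for every $\epsilon>0$. To obtain one, embed the $u$-disk in the strip $\{s>0,\ 0<t<1\}$, preserving area, so that $s$ exceeds $\pi|u|^2$ by an arbitrarily small amount; see \cite[\S3.1]{schlenk}.

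By \cite[Thm.\ 1.4 and Rmk.\ 1.6]{concave}, the domain $\Omega_i$ has the same ECH capacities and volume as a countable disjoint union of balls. The sum of their sizes is at most $a_i+f_i(0)\le(1+\sigma)a_i$, by a lemma of McDuff \cite[Lem.\ 3.6]{ruelleech}. Let $w_1,w_2,\ldots$ list the sizes of all these balls, so that $V_2=V_1+\sum_jw_j^2$.

For real $N>0$, put $d_j=\lfloor Nw_j\rfloor$ and
\[
l=\sum_j\frac{d_j^2+d_j}{2}=\frac{N^2}{2}\sum_jw_j^2+O(N).
\]
The capacity of $B(w)$ with index $(d^2+d)/2$ is $dw$. So monotonicity and the disjoint union property give $c_{k+l}(X_2)\ge c_k(X_1)+\sum_jd_jw_j$. Also
\[
\sum_jd_jw_j-\frac lN=\sum_j\left(\frac{Nw_j^2}{2}-\frac{d_j}{2N}-\frac{(Nw_j-d_j)^2}{2N}\right)\ge\frac N2\sum_jw_j^2-\frac12\sum_jw_j-o(1).
\]
For the last step, note that $(Nw_j-d_j)^2/N\le\min(1/N,w_j)$.

Suppose that $k=N^2V_1/2+O(N)$. Then $\sqrt{2kV_1}=k/N+NV_1/2+o(1)$. On the other hand, $\sqrt{2(k+l)V_2}\le(k+l)/N+NV_2/2$. Combining these facts,
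\[
e_{k+l}(X_2)\ge e_k(X_1)-\frac12\sum_jw_j-o(1).
\]
For the second inequality of the lemma, prescribe $k$ and take $N=\sqrt{2k/V_1}$. For the first, prescribe $K=k+l$ and take $N=\sqrt{2K/V_2}$.
\end{proof}

Identify $\partial X^\pm$ with $Y$ by projecting along $s$. The symplectic form then restricts to $\iota_{R^\pm}(\lambda\wedge d\lambda)$. Here $R^\pm$ equals $\partial_t\pm\chi X_H$ in the flow box, for a suitable sign convention for $X_H$, and equals $R$ elsewhere. So the Reeb flow of $\partial X^\pm$ is a time change of the flow of $R^\pm$ with the same flux through transversals. Such a time change does not affect $\Ru$, $\Lambda$ or $\Pi$. We may therefore compute these invariants of $X^\pm$ using $R^\pm$ and the original volume form.

Finally, fix a transversal $S_0$ whose interior meets every trajectory. Choose a Borel set $K\subset\op{int}(S_0)$ which meets each closed orbit exactly once and meets no other trajectory. Then
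\begin{equation}
\label{eqn:K}
\area(K)=\Pi(X).
\end{equation}
More generally, for any of our flows, the closed orbits meeting a subset of a transversal contribute at most the area of that subset to $\Pi$.

\subsection{Quarter turns}

\begin{proposition}
\label{prop:rough}
There is an absolute constant $C$ such that $\delta(X)\le C\,\Pi(X)$ for every nice star-shaped domain $X$.
\end{proposition}

\begin{proof}
Fix $\epsilon>0$. Apply Rokhlin's lemma to the aperiodic part of the return map of $S_0$. It gives a set of arbitrarily small area meeting almost every nonperiodic trajectory. Enclose the union of this set and $K$ in an open set of slightly larger area. By Vitali's covering theorem, that open set is, up to a null set, a countable disjoint union of closed disks. Keeping finitely many of them, we obtain a transversal $S$ such that $\area(S)\le\Pi(X)+\epsilon$ and the trajectories missing $S$ have volume less than $\epsilon$.

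The first return map $\psi$ of $S$ is smooth on an open subset $S'$ of full measure. The function $\log\|d\psi\|$, computed in the Darboux coordinates, is bounded by a constant times the return time and so is integrable. For twists supported in $S$, the return map of $R^\pm$ is $\psi^\pm=\psi\circ\varphi^{\pm1}$, and trajectories missing $S$ are unchanged. Cutting the other trajectories at their visits to $S$ and applying the ergodic theorem, we get
\begin{equation}
\label{eqn:twisted}
\Lambda(X^\pm)\le\int_S\log\|d\psi^\pm\|\,d\lambda+C_X\epsilon,\qquad\Pi(X^\pm)\le\area(S)+C_X\epsilon .
\end{equation}
Here $C_X$ depends only on $X$.

We will use twists with $|f_i'|\le1/4$. These satisfy
\begin{equation}
\label{eqn:ruelletwist}
|\Ru(X^\pm)-\Ru(X)|\le C\area(S)
\end{equation}
with $C$ absolute. To see this, choose the global trivialization to agree with the coordinate trivialization on the flow box. For each of the three flows, the trajectories meeting $S$ contribute to $\Ru$ the integral over $S$ of the rotation number up to the first return. By the quasimorphism property, this holds up to an error of at most $\area(S)$. For $R^\pm$, the path of matrices starting at $y$ is the linearized twist followed by the path for $R$ starting at $\varphi^{\pm1}(y)$. The linearized twist has rotation number at most $2$ in absolute value, since tangents to the invariant ellipses make less than one turn. As $\varphi$ preserves area, \eqref{eqn:ruelletwist} follows.

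We now choose the twist. Given $A\in\op{Sp}(2)$, there is a rotation matrix $O$ with $\op{tr}(A^{-1}O)=0$, because this trace changes sign when $O$ is replaced by $-O$. Then $Q=A^{-1}O$ satisfies $Q^2=-1$. So $Q$ is a quarter turn, in one direction or the other, in suitable linear symplectic coordinates. Moreover $AQ^{\pm1}=\pm O$ has norm $1$. Thus each point of $S'$ has a neighborhood on which $\|d\psi\,Q^{\pm1}\|\le2$ for a constant matrix $Q$ of this kind.

Choose finitely many such neighborhoods, relatively compact in $S'$, outside of which the integral of $\log\|d\psi\|$ is less than $\epsilon$. By Vitali's theorem, they contain finitely many disjoint ellipses $D_i$, each invariant about its center under the corresponding $Q$, outside of which this integral is less than $2\epsilon$. We can take the ellipses to be arbitrarily small, and only finitely many shapes occur. So any $H$ with $|f_i'|\le1/4$ is as $C^1$ small as we need.

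For small $\eta>0$, choose $f_i$ with $f_i'=-1/4$ on $[0,(1-\eta)a_i]$ and $f_i''\le1/(\eta a_i)$ everywhere. On the inner part of $D_i$ we have $d\varphi=Q$ or $d\varphi=Q^{-1}$, so $\|d\psi^\pm\|\le2$. The remaining annulus has area $\eta a_i$, and on it $\|d\psi^\pm\|=O(1/\eta)$. Since $\eta\log(1/\eta)\to0$, for small $\eta$ we obtain
\[
\int_S\log\|d\psi^\pm\|\,d\lambda\le\area(S)\log2+3\epsilon .
\]

By \eqref{eqn:twisted} and Proposition~\ref{prop:lyapunov}, we now have $\delta(X^\pm)\le C\area(S)+C_X'\epsilon$, with $C$ absolute and $C_X'$ depending only on $X$. By Lemma~\ref{lem:twist} and \eqref{eqn:ruelletwist}, the same bound holds for $\delta(X)$ with a larger absolute constant. Letting $\epsilon\to0$ completes the proof.
\end{proof}

\subsection{Completing the proof of the main theorem}
\label{sec:complete}

Proposition~\ref{prop:rough} already proves Conjecture~\ref{conj}. One more twist gives the sharp constant.

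\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\epsilon>0$. Choose finitely many disjoint round disks $D_i\subset\op{int}(S_0)$ whose union $S$ differs from $K$ by a set of area less than $\epsilon$. Choose the functions $f_i$ so that $f_i'$ is strictly increasing. Then only countably many circles have rational rotation number, so the periodic points of $\varphi$ in $S$ have measure zero. After multiplying the $f_i$ by a small constant, we have $|f_i'|\le\epsilon$ and $|\Ru(X^\pm)-\Ru(X)|\le\epsilon$.

We claim that $\Pi(X^\pm)\le3\epsilon$. The closed orbits of $R^\pm$ are of three kinds.
\begin{itemize}
\item Those which miss $S$ are closed orbits of $R$. They meet $K\setminus S$, and contribute at most $\epsilon$.
\item Those which meet $S$ at a point $z$ with $z\notin K$ or $\varphi^{\pm1}(z)\notin K$ contribute at most $2\epsilon$.
\item For any other closed orbit, let $z$ be one of its points in $S$. Its next point in $S$ lies both in $K$ and on the closed $R$-orbit through $\varphi^{\pm1}(z)\in K$. So this next point is $\varphi^{\pm1}(z)$ itself. Hence $z$ is a periodic point of $\varphi$, and these orbits contribute zero.
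\end{itemize}
This proves the claim, and Proposition~\ref{prop:rough} gives $\delta(X^\pm)\le3C\epsilon$. By Lemma~\ref{lem:twist} and \eqref{eqn:K},
\[
\delta(X)\le3C\epsilon+\frac\epsilon2+\frac{1+\epsilon}{2}\,(\Pi(X)+\epsilon).
\]
Since $\epsilon$ is arbitrary, $\delta(X)\le\frac12\Pi(X)$.
\end{proof}

\end{document}
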